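\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\Z{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand\KK{\mathbb{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\cG{\mathcal{G}}
\newcommand\cC{\mathcal{C}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fa{\mathfrak{a}}
\newcommand\vol{\operatorname{vol}}

\begin{document}
\title[Correlations at quadratic and parallel arguments]
{Correlations of representation functions\\ at quadratic and parallel arguments}
\author{Claude}
\date{Autonomous unpublished manuscript}

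\begin{abstract}
We extend Matthiesen's asymptotic formula for linear correlations of
representation functions of binary quadratic forms to systems containing any
number of quadratic polynomials in a linear form, and any number of pairs of
parallel linear forms. The error term saves a factor $\exp((\log N)^c)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a \emph{form} we mean a primitive integral binary quadratic form $f$ whose
discriminant $D$ is not a square, and which is positive definite if $D<0$. Its
representation function is
$$r_f(m)=|\{z\in\Z^2/\mathcal E_f: f(z)=m\}|,$$
where $\mathcal E_f$ is the group of proper automorphs. Put
$c_f=2\pi/(|\mathcal E_f|\sqrt{-D})$ if $D<0$ and
$c_f=(\log\varepsilon)/\sqrt D$ if $D>0$, where $\varepsilon>1$ is the least
unit of norm $+1$ in the order of discriminant $D$. Let $\rho_{f,m}(q)$ be the
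number of solutions of $f(z)\equiv m$ modulo $q$.

Matthiesen \cite{M1,M2} evaluated $\sum_n\prod_i r_{f_i}(\psi_i(n))$ over convex
bodies in $[-N,N]^d$, with error $o(N^d)$, when the $\psi_i$ are affine-linear
and no two are parallel. We shall treat the polynomials
$$\psi_i=P_i\circ\ell_i,$$
where $\ell_i:\Z^d\to\Z$ is a primitive linear form and $P_i\in\Z[x]$ is
irreducible over $\QQ$, of degree $1$ or $2$. We call $\psi_i$ and $\psi_j$
\emph{parallel} if $\ell_i=\pm\ell_j$. A non-square integer $\Delta$ is
\emph{exceptional} for $f$ if $\sqrt\Delta$ lies in $\QQ(\sqrt D)$, or in a
cyclic quartic extension of $\QQ(\sqrt D)$ inside the narrow ring class field of
discriminant $D$. Each $f$ has only finitely many exceptional square classes,
and for $x^2+y^2$ the only one is that of $-1$.

\begin{theorem}\label{thm:main}
Let $f_1,\dots,f_t$ be forms and let $\psi_1,\dots,\psi_t$ be as above. Suppose
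that
\begin{enumerate}[\upshape(i)]
\item no two of the $\psi_i$ are proportional;
\item in each class of parallel $\psi_i$ the degrees add up to at most $2$;
\item if $P_i$ is quadratic, its discriminant is not exceptional for $f_i$.
\end{enumerate}
Let $K\subset[-N,N]^d$ be a convex body on which $\psi_i\geq0$ whenever $f_i$ is
definite. Then there is $c=c(t)>0$ such that
$$\sum_{n\in\Z^d\cap K}\prod_{i=1}^t r_{f_i}(\psi_i(n))
=\beta_\infty\prod_p\beta_p+O\big(N^d\exp(-(\log N)^c)\big).$$
Here the product is taken in increasing order of $p$, and
$$\beta_\infty=\vol(K)\prod_{i=1}^t c_{f_i},\qquad
\beta_p=\lim_{j\to\infty}\E_{a\in(\Z/p^j\Z)^d}
\prod_{i=1}^t\frac{\rho_{f_i,\psi_i(a)}(p^j)}{p^j}.$$
\end{theorem}

For example, if $r$ counts representations as a sum of two squares, we obtain
for every $J$ an asymptotic formula for each of
$$\sum_{a,b\leq N}\prod_{j=1}^{J}r\big((a+jb)^2+2\big)
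\quad\text{and}\quad
\sum_{a,b\leq N}\prod_{j=1}^{J}r(a+jb)\,r(a+jb+1).$$

Matthiesen's theorem has been extended to norm forms \cite{BM} and to a wide
class of multiplicative functions \cite{M3}. For $r$ and four binary linear
forms, a power of $\log N$ is saved in \cite{HB,BB}. The inverse theorem of Leng,
Sah and Sawhney \cite{LSS} has also been used to obtain quantitative uniformity
estimates for $r$ itself; see Fornal and Krause \cite{FK}. These results concern
linear arguments, no two of them parallel. At the other extreme, a single class of
total degree $2$ leads to the classical problem of counting integer points on an
affine quadric; see \cite{Es,Ho,BR}.

Some hypothesis like (iii) is needed, since $\sum_{n\leq N}r(n^2+1)$ has order
$N\log N$. We expect that (ii) can be dropped and that a power of $N$ can be
saved, but we prove neither. Total degree $3$ in (ii) would already cover
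$\sum_{n\leq N}r(n)r(n+1)r(n+2)$, which is an open problem.

As in \cite{M1,M2}, we follow the strategy of Green and Tao \cite{GT1}. The main
task is to show that $r_f(P(n))$, say, does not correlate with nilsequences once a
short divisor sum has been subtracted. The difficulty is that a quadratic $P(n)$
has divisors of size $N$, each of which confines $n$ to a few progressions of
bounded length. Our argument uses no equidistribution theory on nilmanifolds. We
prove instead a strong Tur\'an--Kubilius estimate, twisted by a nilsequence, for the
integer points of a quadric. Along a short orbit of the orthogonal group a
nilsequence displays few patterns, whereas divisibility by primes behaves
randomly. The estimate allows us to move a prime from one factor of $P(n)$ to the
other, and this produces the cancellation.

Several ideas have precedents. The use of the Tur\'an--Kubilius inequality to
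prove orthogonality goes back to Daboussi and K\'atai \cite{Ka}. Playing entropy
against concentration in the residues modulo primes is suggested by Tao's work
\cite{Ta}. For the polynomial complexity of nilsystems see \cite{HKM}.

Implied constants may depend on the $f_i$ and the $\psi_i$, and $N$ is assumed to
be large. We put $\cL=\log N$, $\eta=1/(20t)$ and
\begin{equation}\label{eq:par}
E=\exp(\cL^{1/20}),\quad R=\exp(\cL^{1/10}),\quad Y=\exp(\cL^{1/2}),\quad
k=2\lceil\cL^{1/5}\rceil.
\end{equation}
Thus $E=R^{o(1)}$, $R^k=Y^{o(1)}$ and $Y^k=N^{o(1)}$. For vectors and matrices,
$|\cdot|$ is the maximum norm. The divisor function is $\tau$, with $\tau(0)=1$.

\section{Representation by binary forms}

We first collect some classical facts about a form $f$ of discriminant $D$. The
group $\mathcal E_f$ has a fundamental domain $\mathcal F_f$, made up of the
origin and at most two half-open sectors, on which $|z|^2\ll|f(z)|$; see
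\cite[\S2]{M2}. The group $\mathrm O(f,\Z)$ has $O(\log T)$ elements of norm at
most $T$, and $r_f(m)\ll\tau(m)$.

Let $\chi=(\frac D\cdot)$. For $m\ne0$, Hensel's lemma shows that
$\sigma_p(m)=p^{-j}\rho_{f,m}(p^j)$ is independent of $j>2v_p(2m)$. If $p\nmid D$,
then
\begin{equation}\label{eq:sigma}
\sigma_p(m)=\Big(1-\frac{\chi(p)}p\Big)\sum_{0\leq j\leq v_p(m)}\chi(p)^j.
\end{equation}
Sorting the solutions $z$ by the power of $p$ dividing them gives
\begin{equation}\label{eq:rho}
\rho_{f,m}(p^j)\ll(1+\min(j,v_p(m)))p^j,\qquad \rho_{f,m}(q)\ll q\tau(q).
\end{equation}
These two bounds hold for every fixed non-degenerate binary quadratic form.

Let $\bar r_f$ be the average of $r_{f'}$ over the proper classes $f'$ in the genus
of $f$, and let $\sigma=\prod_{p\mid D}\sigma_p$. Suppose that $m\neq0$, and that
$m>0$ if $D<0$. Siegel's formula \cite{Si} reads
\begin{equation}\label{eq:siegel}
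\bar r_f(m)=\frac{c_f}2\prod_p\sigma_p(m)
=\frac{c_f}{2L(1,\chi)}\,\sigma(m)\sum_{a\mid m}\chi(a).
\end{equation}
Write $|m|=m_0m_1$ with $m_0\mid D^\infty$ and $(m_1,D)=1$. By Hilbert
reciprocity, $f$ fails to represent $m$ over an even number of completions of
$\QQ$. Hence
\begin{equation}\label{eq:hilbert}
\sigma(m)\neq0\quad\Longrightarrow\quad\chi(m_1)=1.
\end{equation}

Let $J=\lfloor\log E\rfloor$. Put $\sigma^*(m)=\sigma(m)$ if $v_p(m)<J$ for all
$p\mid D$, and $\sigma^*(m)=0$ otherwise. Then $\sigma^*\ll\cL^{O(1)}$, and
$\sigma^*$ has period $q_0=|D|^{2J+1}=E^{O(1)}$. On the support of $\sigma^*$, the
class of $m$ modulo $q_0$ determines $m_0$. Our approximation to $r_f$ is
$$r_f^Z(m)=\frac{c_f}{L(1,\chi)}\,\sigma^*(m)\sum_{a\mid m,\ a\leq Z}\chi(a),$$
except that $r_f^Z(m)=0$ if $D<0$ and $m<0$.

Each $P_i$ has $O(\tau(a))$ roots modulo $a$, and by \cite{vdC} every fixed moment
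of $\tau(P_i(n))$ over $|n|\ll N$ is $\cL^{O(1)}$. Thus, if $\mathcal N$ is a set of
at most $\theta N^d$ points $n\in\Z^d$ with $|n|\ll N$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\sum_{n\in\mathcal N}\prod_i\tau(\psi_i(n))^{O(1)}\ll\theta^{3/4}N^d\cL^{O(1)}.
\end{equation}
We shall also use this with $d=1$.

\begin{lemma}\label{lem:main-term}
In the setting of Theorem \ref{thm:main}, let $N^\eta\leq Z_i\leq N^{3\eta}$. Then
$$\sum_{n\in\Z^d\cap K}\prod_i r_{f_i}^{Z_i}(\psi_i(n))
=\beta_\infty\prod_p\beta_p+O(N^dE^{-1/5}).$$
\end{lemma}

\begin{proof}
The convention for negative arguments plays no role on $K$. Opening the divisor
sums gives at most $N^{3/20}$ terms, each periodic with period at most $N^{1/5}$.
Up to $O(N^{d-1/2})$, our sum is therefore $\beta_\infty\prod_iL(1,\chi_i)^{-1}$
times
$$\int_{\widehat\Z^d}\prod_i\Big(\sigma_i^*(\psi_i(x))
\sum_{a_i\leq Z_i}\chi_i(a_i)1_{a_i\mid\psi_i(x)}\Big)\,dx.$$
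Replacing $\sigma_i^*$ by $\sigma_i$ alters the integrand on a set of measure
$O(E^{-1/2})$. The $\sigma_i(\psi_i(x))$ have bounded moments, and the moments of
the inner sums are at most $\prod_{p\leq N}(1+O(1/p))$. So the replacement costs
$O(E^{-1/5})$. The integral then becomes $\sum_{a_i\leq Z_i}\gamma(a_1,\dots,a_t)$,
where the Dirichlet series $\sum\gamma(a)\prod_ia_i^{-s_i}$ has an Euler product
$\prod_pG_p(s)$. By \eqref{eq:sigma}, \eqref{eq:rho} and dominated convergence,
$$G_p(0)=\beta_p\prod_i(1-\chi_i(p)/p)^{-1}.$$

Let $L_i(s)=L(s,\chi_i)$ if $P_i$ is linear. If $P_i$ is quadratic of discriminant
$\Delta_i$, let $L_i(s)=L(s,\chi_i)L(s,\chi_i(\frac{\Delta_i}\cdot))$. By (iii) all
these characters are non-principal, so the series for $L_i(1)$, truncated at $x$,
has error $O(\min(1,x^{-1/2}))$. For large $p$, the coefficients of $p^{-s_i}$ in
$G_p(s)$ and in $L_i(1+s_i)$ agree. If $j_1+\dots+j_t\geq2$ and
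$j=\max(2,j_1,\dots,j_t)$, then by (i) and (ii) the set on which
$p^{j_i}\mid\psi_i$ for all $i$ has measure $O(jp^{-j})$. Hence
$$\prod_pG_p(s)=\Xi(s)\prod_iL_i(1+s_i),$$
where the Dirichlet series $\Xi$ converges absolutely for $\Re s_i\geq-1/(8t)$.
Writing $\gamma$ as the corresponding convolution, we find that
$$\sum_{a_i\leq Z_i}\gamma(a)=\Xi(0)\prod_iL_i(1)+O(N^{-\eta/(8t)}).$$
The Euler products for the $L_i(1)$ converge, so the main term is $\prod_pG_p(0)$.
\end{proof}

\section{Reduction to a non-correlation estimate}

Only one property of nilsequences will be used. Say that $\Phi:\R\to\C$, with
$|\Phi|\leq1$, has \emph{entropy at most $H$} if the following holds for every
$T\geq2$. There is a set of at most $T^H$ functions on $\Z^{16}\cap[-T,T]^{16}$,
all bounded by $1$, such that for every real polynomial $u$ of degree at most $2$
in $16$ variables, $\Phi\circ u$ is uniformly within $1/T$ of one of them. We
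always take $H\geq1$.

Translation preserves entropy. A product of two functions of entropy at most $H$
has entropy at most $4H$, as one sees by using $T^2$ in place of $T$. We also
recall that
\begin{equation}\label{eq:signs}
\text{$j$ affine functions on $\R^e$ display $O_e(j^e)$ sign patterns.}
\end{equation}
Applied to the coefficients of $u$, this shows that splicing two functions of
entropy at most $H$ at a point of $\R$ gives a function of entropy $O(H)$.

We use the terminology of \cite{GT2,LSS} for nilmanifolds. The inverse theorem
\cite[Theorem 1.2]{LSS} states the following. If $0<\delta<1/2$, $|\phi|\leq1$ and
$\|\phi\|_{U^{s+1}[N]}\geq\delta$, then $\phi$ has correlation at least $1/M$ with a
nilsequence $F(g(n)\Gamma)$ of degree $s$ and dimension $e$, whose complexity and
Lipschitz norm are at most $M$, where $e,\log M\ll_s(\log(2/\delta))^{O_s(1)}$.

\begin{lemma}\label{lem:nil}
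If $|F|\leq1$ and $M\geq e+2$, such a nilsequence extends to a function on $\R$ of
entropy $O_s(e\log M)$.
\end{lemma}

\begin{proof}
Let $G=G_1\supset\dots\supset G_{s+1}=\{1\}$ be the filtration. Mal'cev coordinates
identify $G$ with $\R^e$ and $\Gamma$ with $\Z^e$. The coordinates of $g(n)$ are
polynomials of degree $O_s(1)$, which defines the extension. By the
Baker--Campbell--Hausdorff formula, the group operations are polynomial maps of
degree $O_s(1)$ with coefficients of size $M^{O_s(1)}$. The distance from $x$ to
$y$ is at most the norm of the coordinate vector of $xy^{-1}$. So on points with
coordinates at most $A\geq1$, the function $F$ is $(AM)^{O_s(1)}$-Lipschitz in the
coordinates.

Given $u$, consider the polynomial map $g\circ u$. For $i=1,\dots,s$ in turn,
multiply it on the right by a map whose coordinates belonging to $G_i/G_{i+1}$ are
integer polynomials and whose other coordinates vanish. This adds those
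polynomials to the corresponding coordinates, and leaves the earlier coordinates
unchanged. It does not affect the image in $G/\Gamma$ at integer points. We may
thus arrange that all coordinates are polynomials of degree $O_s(1)$ with
coefficients in $[0,1)$. Rounding these $O_s(e)$ coefficients to multiples of
$(MT)^{-O_s(1)}$ changes the values of $F$ on $[-T,T]^{16}$ by at most $1/T$, and
leaves $(MT)^{O_s(e)}$ possibilities.
\end{proof}

We need the inverse theorem for unbounded functions. The device of replacing one
function at a time is borrowed from \cite{TT}; see also \cite{TW}.

\begin{lemma}\label{lem:inverse}
Identify an interval $I$ of $N'$ integers with $\Z/N'\Z$. Suppose that
$\E_{I}|\phi|^{2^{s+1}}\leq1$ and $\|\phi\|_{U^{s+1}(\Z/N'\Z)}\geq\delta$, where
$0<\delta<1/2$. Then $|\E_I\,\phi\Phi|\geq e^{-H}$ for some $\Phi$ of entropy at most
$H\ll_s(\log(2/\delta))^{O_s(1)}$.
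\end{lemma}

\begin{proof}
If $|\phi|\leq1$, cut $I$ into four almost equal intervals. On one of them the
Gowers norm of $\phi$ is $\gg\delta$, and we apply the inverse theorem and Lemma
\ref{lem:nil}.

In general, consider
$\Lambda=\E_{x,h}\prod_{\omega\in\{0,1\}^{s+1}}\phi_\omega(x+\omega\cdot h)$, where
all $\phi_\omega$ have $L^{2^{s+1}}$-norm at most $1$. Initially each $\phi_\omega$
is $\phi$ or $\bar\phi$, and $\Lambda\geq\delta^{2^{s+1}}$. Fix $\omega\neq0$ and
write $\Lambda=\E\,\phi_\omega\mathcal D$, where $\mathcal D$ is the dual function
formed from the other factors. H\"older's inequality gives $|\mathcal D|\leq1$, and
the Gowers--Cauchy--Schwarz inequality gives
$$|\Lambda|^2\leq\E|\mathcal D|^2\leq\|\mathcal D\|_{U^{s+1}}.$$
By the bounded case, applied to $\mathcal D$, we may replace $\phi_\omega$ by a
function of entropy at most $H'\ll_s(\log(4/|\Lambda|))^{O_s(1)}$ so that the new
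value of $|\Lambda|$ is at least $e^{-H'}$. Do this for each $\omega\neq0$, and then
fix $h$. The product of the resulting cyclic shifts is the required $\Phi$.
\end{proof}

The following estimate will be proved in \S\ref{sec:noncorr}.

\begin{proposition}\label{prop:noncorr}
Let $f,\tilde f$ be fixed forms and let $P,\tilde P\in\Z[x]$ be fixed,
non-proportional and irreducible over $\QQ$, with $\tilde P$ linear. Let
$N^\eta\leq Z\leq N^{3\eta}$, and suppose that one of the following holds:
\begin{enumerate}[\upshape(A)]
\item $P$ is quadratic, its discriminant is not exceptional for $f$, and $U=1$;
\item $P$ is linear and $U=r_{\tilde f}\circ\tilde P$;
\item $P$ is linear, $Z=N^{3\eta}$, and either $U=1$ or
$U=r_{\tilde f}^{N^\eta}\circ\tilde P$.
\end{enumerate}
If $I$ is an interval of integers $|n|\ll N$ and $\Phi$ has entropy at most
$\cL^{1/20}$, then
$$\sum_{n\in I}(r_f-r_f^Z)(P(n))\,U(n)\Phi(n)\ll NE^{-1/4}.$$
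\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that parallel $\psi_i$ have the same $\ell_i$. In each class with two
members put $Z_i=N^\eta$ for the first member, and put $Z_i=N^{3\eta}$ for all other
$i$. For each $\ell$ that occurs, set
$$\Theta_\ell=\prod_{\ell_i=\ell}r_{f_i}\circ P_i,\qquad
\Theta_\ell^\sharp=\prod_{\ell_i=\ell}r_{f_i}^{Z_i}\circ P_i.$$
Choose a prime $N'\asymp N$ such that $I=(-N'/2,N'/2)$ contains all the sets
$\ell([-2N,2N]^d)$. By Proposition \ref{prop:noncorr}, the function
$\Theta_\ell-\Theta_\ell^\sharp$ has correlation $O(E^{-1/4})$ on $I$ with every
$\Phi$ of entropy at most $\cL^{1/20}$. (For a class with two members, use (B) to
replace the first factor and then (C) to replace the second.) By
\eqref{eq:holder} and Lemma \ref{lem:inverse}, there is $c=c(t)>0$ with
\begin{equation}\label{eq:gowers}
\|\Theta_\ell-\Theta_\ell^\sharp\|_{U^{t+1}(\Z/N'\Z)}\ll\cL^{O(1)}\exp(-\cL^{2c}).
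\end{equation}

In view of Lemma \ref{lem:main-term}, it remains to bound sums
$$\sum_n1_K(n)\,(\Theta_\ell-\Theta_\ell^\sharp)(\ell(n))
\prod_{\ell'\neq\ell}\phi_{\ell'}(\ell'(n)),\qquad
\phi_{\ell'}\in\{\Theta_{\ell'},\Theta_{\ell'}^\sharp\}.$$
Let $T=\exp(2\cL^c)$. Replace $\phi_{\ell'}$ by $0$ wherever $|\phi_{\ell'}|>T$, and
convolve $1_K$ with the uniform measure on $\Z^d\cap[-N/T,N/T]^d$. By
\eqref{eq:holder} this costs $O(N^dT^{-3/4}\cL^{O(1)})$. By Parseval's identity, the
Fourier coefficients of the new cut-off on $(\Z/N'\Z)^d$ have absolute sum
$O(T^{d/2})$. At this cost we may replace the cut-off by a character.

Choose $e_0,\dots,e_t\in\Z^d$ outside $\ker\ell$ such that each $\ell'\neq\ell$
vanishes at some $e_i$. Substitute $n+\sum_ih_ie_i$ for $n$, and average over
$h_i\in\Z/N'\Z$. Apart from $\Theta_\ell-\Theta^\sharp_\ell$, the summand is a
product of factors each of which omits some $h_i$. So $t+1$ applications of the
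Cauchy--Schwarz inequality bound what remains by $O(N^dT^{t+d/2})$ times the norm
in \eqref{eq:gowers}. This is acceptable.
\end{proof}

\section{Prime divisors on quadrics}

In this section $\cP$ is a set of primes in $[Y,2Y]$, the function $\Phi$ has
entropy at most $\cL^{1/20}$, and $u$, $u_y$ are real polynomials of degree at most
$2$. All estimates are uniform in these data.

\begin{lemma}\label{lem:union}
Let $\cG$ be a set of points of $\Z^{16}$ of norm at most $R^{O(1)}$. For $p\in\cP$,
let $S_p$ be a finite set with subsets $A_{p,g}$, $g\in\cG$, all of the same density
$\delta_p\ll1/p$. Let $y$ be a random variable with finite range, which determines
elements $y_p\in S_p$, a set $B_y\subset\cG$ and a polynomial $u_y$. Suppose that
\begin{enumerate}[\upshape(1)]
\item for any set of at most $k$ primes of $\cP$, the joint law of the $y_p$ is
within $Y^{-2k}$ of the uniform law in total variation;
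\item $B_y$ takes at most $R^{O(1)}$ values;
\item $\sum_p|A_{p,g}\cap A_{p,g'}|/|S_p|\leq Y^{-1/2}$ for distinct $g,g'$ in the
same $B_y$.
\end{enumerate}
Then $W_g=\sum_{p\in\cP}(1_{A_{p,g}}(y_p)-\delta_p)$ satisfies
$$\E\Big|\sum_{g\in B_y}\Phi(u_y(g))W_g\Big|\ll k\,(\E|B_y|)^{1/2}+1.$$
\end{lemma}

\begin{proof}
Fix a non-empty value $B$ of $B_y$ and a function $\pi$ on $B$ bounded by $1$. Put
$$\xi_p=\sum_{g\in B}\pi(g)(1_{A_{p,g}}(y_p)-\delta_p).$$
Suppose for the moment that the $y_p$ are uniform and independent. Then
$\E\xi_p=0$. Distinguishing whether $y_p$ lies in one or in several of the
$A_{p,g}$, we obtain from (3) and \eqref{eq:par}, for $2\leq j\leq k$,
$$\sum_p\E|\xi_p|^j\leq2^j\Big(|B|\sum_p\delta_p+|B|^{j+2}Y^{-1/2}\Big)\ll2^j|B|.$$
Expand $\E|\sum_p\xi_p|^k$ and sort the terms according to which primes coincide.
There are at most $k^k$ such partitions, and only those without singletons
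contribute. Hence
\begin{equation}\label{eq:moment}
\E\Big|\sum_{g\in B}\pi(g)W_g\Big|^k\leq O(k)^k|B|^{k/2}.
\end{equation}
By (1), passing to the true law changes the left side by at most
$2|\cP|^k|B|^kY^{-2k}\leq2$, so \eqref{eq:moment} remains valid. In the same way,
(1) alone gives $\E W_g^2\ll1$.

Apply the definition of entropy with $T=R^{O(1)}$, chosen so that $T\geq|\cG|$ and
$\cG\subset[-T,T]^{16}$. At a cost of $O(1)$, we may replace $\Phi\circ u_y$ by a
member $\pi$ of a fixed family. By (2), the number of pairs $(B,\pi)$ is
$\exp(O(\cL^{3/20}))\leq e^k$. Therefore
$$M(y)=\max_{(B,\pi)}|B|^{-1/2}\Big|\sum_{g\in B}\pi(g)W_g\Big|$$
satisfies $\E M^k\leq O(k)^k$, and so $\E M^2\ll k^2$. The expectation in the lemma
is at most $\E(|B_y|^{1/2}M(y))+O(1)$, and we finish by Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{lem:lines}
Let $X\geq N^\eta$, let $I'$ be an interval of length $O(X)$, and let $x_p\in\Z$.
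Then
$$\sum_{x\in I'}\Phi(u(x))\sum_{p\in\cP}\Big(1_{x\equiv x_p\,(p)}-\frac1p\Big)
\ll XR^{-1/3}.$$
\end{lemma}

\begin{proof}
Write $x=\lfloor R\rfloor y+g$ with $0\leq g<\lfloor R\rfloor$, where $y$ runs over
an interval of length $\asymp X/R$. Apply Lemma \ref{lem:union} with
$y_p=y\bmod p$ and with $B_y$ the interval of those $g$ for which $x\in I'$. For
each $p$ the $A_{p,g}$ are distinct singletons. We obtain $O(kXR^{-1/2})$.
\end{proof}

Now fix an integer $h\neq0$ and a non-degenerate indefinite integral quadratic form
$Q$ in $\nu\in\{3,4\}$ variables. If $\nu=3$, assume that $-h\det Q$ is not a
rational square. Let $V$ be the quadric $Q=h$, assume that $V(\Z)\neq\emptyset$, and
put
$$V_X=\{v\in V(\Z):|v|\leq X\},\qquad\Gamma_Q=\mathrm O(Q,\Z).$$

\begin{lemma}\label{lem:count}
For large $X$ we have $|V_X|\asymp X^{\nu-2}$. There is $\varrho>0$ such that, if
$q$ is square-free with all prime factors sufficiently large, each class in
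$V(\Z/q\Z)$ contains
$$|V_X|/|V(\Z/q\Z)|+O(q^{O(1)}X^{\nu-2-\varrho})$$
points of $V_X$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the group of integral points of $\operatorname{Spin}(Q)$, and
$\Lambda_q$ its principal congruence subgroup. The set $V(\Z)$ consists of finitely
many $\Lambda$-orbits. For $v\in V(\Z)$, Browning and Gorodnik
\cite[Theorem 2.1]{BG} evaluate $|\Lambda_qv\cap V_X|$ with an error
$O(q^{O(1)}X^{\nu-2-\varrho})$, uniformly in $v$. Their main term is the volume
($\asymp X^{\nu-2}$) of a ball in the real orbit of $v$, multiplied by the ratio of
the covolumes of $\operatorname{Stab}_{\Lambda_q}(v)$ and $\Lambda_q$. As
$\Lambda_q$ is normal in $\Lambda$, this is constant on $\Lambda v$. By strong
approximation, $\Lambda$ is transitive on $V(\Z/q\Z)$. So all residue classes contain
equally many of the at most $q^{O(1)}$ orbits of $\Lambda_q$ in $\Lambda v$, and the
lemma follows.

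The cited theorem assumes that the group is $\QQ$-simple, which fails only if
$\nu=4$ and $\det Q$ is a square. In that case $Q/h$ is the norm form of an
indefinite quaternion algebra, in which $\Z^4$ is a lattice. We then let $\Lambda$
be the norm one group of the left order of this lattice. By
\cite[Theorem 3.2]{NS}, applied with the norm $\gamma\mapsto|\gamma v|$, the cosets
of $\Lambda_q$ equidistribute in norm balls with a power saving that is uniform in
$q$. We conclude as before.
\end{proof}

For the rest of this section, $N^{\eta/2}\leq X\leq N^2$.

\begin{lemma}\label{lem:reduce}
All but $O(X^{\nu-2}/R)$ points $v\in V_X$ can be written as $v=gy$, with
$y\in V_{X/R}$, $g\in\Gamma_Q$ and $|g|\leq R^{O(1)}$.
\end{lemma}

\begin{proof}
We may assume that $|v|>X/R$. Let $T=R^C$, with $C$ a large constant. Fix a Euclidean
norm and an orthogonal splitting of $\R^\nu$ for which
$Q(v)=\|v_+\|^2-\|v_-\|^2$. The vectors
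$$e_\pm=\frac1{\sqrt2}\Big(\frac{v_+}{\|v_+\|}\pm\frac{v_-}{\|v_-\|}\Big)$$
are orthonormal and isotropic, and $v=\alpha e_++\beta e_-$ with $\alpha\ll X$ and
$\beta\ll R/X$. Let $a\in\mathrm O(Q,\R)$ multiply $e_\pm$ by $T^{\mp1}$ and fix their
orthogonal complement. Then $\|av\|\ll X/T$.

The positive form $x\mapsto\|ax\|^2$ is a Hermite majorant of $Q$. Let $\lambda^2$ be
its minimum on $\Z^\nu\setminus\{0\}$, and let the columns of
$g_1\in\mathrm{GL}_\nu(\Z)$ be a Minkowski-reduced basis for it. Then $|g_1|\ll T^2$
and $|g_1^{-1}v|\ll\|av\|/\lambda$. By a theorem of Hermite and Siegel (see
\cite[\S5]{Bo}), only finitely many integral quadratic forms of given rank and
non-zero determinant have a reduced majorant. As $Q\circ g_1$ is one of them, we have
$g_1=gg_0$ with $g\in\Gamma_Q$ and $g_0$ in a fixed finite set. If
$\lambda\geq R^2/T$, then $|g^{-1}v|\ll X/R^2$ and we are done.

Otherwise there is a non-zero $x\in\Z^\nu$ with $\|ax\|<R^2/T$. Then $|Q(x)|<1$, so
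$x$ is isotropic. Also $|x|\ll R^2$, and $v$ lies within $O(R^2X/T)$ of the line
$\R x$. There are $O(R^{2\nu})$ such $x$. It thus suffices to show that each of them
accounts for at most $R^{O(1)}X^{\nu-2}/T$ points, where from now on the exponents
$O(1)$ do not depend on $C$.

Fix a basis of $\QQ^\nu$ consisting of isotropic vectors. Some member $x_0$ is not
$Q$-orthogonal to $x$, and the reflection in $x-x_0$ takes $x$ to $x_0$. In fixed
rational coordinates with $x_0$ on the first axis, $Q=y_1y_2-Q_1(y')$ with $Q_1$
integral. Apply the reflection to $v$, and clear denominators by an integer
$1\leq j\leq R^{O(1)}$ that depends only on $x$. We obtain an integer solution of
$$y_1y_2=Q_1(y')+j^2h,\qquad|y_1|\leq R^{O(1)}X,\qquad
|y_2|,|y'|\leq X':=R^{O(1)}X/T.$$
There are no solutions with $y_2=0$ if $\nu=3$, because $-h\det Q$ is not a square.
If $\nu=4$ there are at most $XN^{o(1)}$. If $|y_2|=e\geq1$, then $y'$ lies in one of
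$O(j\tau(e)e^{\nu-3})$ classes modulo $e$; for $\nu=4$ this follows from
\eqref{eq:rho}. The number of these solutions is
$$\ll j\sum_{e\leq X'}\tau(e)e^{\nu-3}(X'/e)^{\nu-2}\ll R^{O(1)}X^{\nu-2}/T,$$
as required.
\end{proof}

A \emph{region} is a subset of $V_X$ defined by conditions on the signs of $O(1)$
real polynomials of degree at most $2$, and on the residue of $v$ to one modulus at
most $R$. Let $\KK$ be $\QQ$ or a fixed quadratic field. Let $\mu$ be a linear form
in $\nu$ variables whose coefficients are integers of $\KK$ of height at most
$N^{O(1)}$. For each $p\in\cP$, suppose given a prime $\fp$ of $\KK$ of norm $p$
that does not divide all these coefficients. Let $\delta_p$ be the proportion of
$V(\F_p)$ on which $\mu\equiv0\pmod\fp$.

\begin{proposition}\label{prop:TK}
Let $\Omega$ be a region. Suppose that, for each $v\in\Omega$, the set
\begin{equation}\label{eq:orbit}
\{\gamma v:\gamma\in\Gamma_Q,\ |\gamma|\leq N,\ \mu\circ\gamma\in\KK\mu\}
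\end{equation}
has $O(\cL^2)$ points in $\Omega$. Then
$$\sum_{v\in\Omega}\Phi(u(v))\sum_{p\in\cP}\big(1_{\fp\mid\mu(v)}-\delta_p\big)
\ll X^{\nu-2}R^{-1/3}.$$
\end{proposition}

\begin{proof}
We have $|V(\F_p)|\asymp p^{\nu-1}$. Since $p\nmid h$, a linear subspace of dimension
$j$ contains at most $2p^{j-1}$ points of $V(\F_p)$. In particular
$\delta_p\ll1/p$. By Lemma \ref{lem:count}, the sum over $p$ has mean square $O(1)$
on $V_X$. So the exceptional points of Lemma \ref{lem:reduce} contribute
$O(X^{\nu-2}R^{-1/2})$.

Let $\cG$ be the set of matrices allowed in that lemma, ordered in any way. For
non-exceptional $v$, let $g(v)$ be the first $g\in\cG$ with $|g^{-1}v|\leq X/R$. For
$y\in V_{X/R}$ put
$$B_y=\{g\in\cG:gy\in\Omega,\ g(gy)=g\}.$$
Every non-exceptional point of $\Omega$ is uniquely of the shape $gy$ with
$g\in B_y$. The set $B_y$ is determined by the residue of $y$ to the modulus of
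$\Omega$ and by the signs of $R^{O(1)}$ polynomials of degree at most $2$ in $y$.
These are affine functions of the monomials in $y$. So by \eqref{eq:signs}, $B_y$
takes at most $R^{O(1)}$ values.

Call $g$ and $g'$ equivalent if $\mu\circ g$ and $\mu\circ g'$ are proportional. The
hypothesis, with $\gamma=g'g^{-1}$, shows that each equivalence class has $O(\cL^2)$
members in $B_y$. Let $B_y^{(j)}$ consist of the $j$-th of these members from each
class, where it exists.

For each $j$ we apply Lemma \ref{lem:union} to the sets $B_y^{(j)}$. We take $y$
uniform in $V_{X/R}$, and
$$S_p=V(\F_p),\qquad A_{p,g}=\{\mu\circ g\equiv0\},\qquad u_y(g)=u(gy).$$
The sets $A_{p,g}$ have density $\delta_p$ because $g$ permutes $V(\F_p)$.
Condition (1) follows from Lemma \ref{lem:count}, since $Y^k=N^{o(1)}$, and (2) has
been checked. If $g,g'$ are inequivalent, the pair $\mu\circ g,\mu\circ g'$ has a
non-zero $2\times2$ minor of norm at most $N^{O(1)}$. It is therefore linearly
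independent modulo $\fp$ for all but $O(\cL)$ primes. Hence the sum in (3) is
$O(\cL/Y+\sum_pp^{-2})$, as required. The total contribution is
$$\ll\cL^2k\,|V_{X/R}|^{1/2}|V_X|^{1/2}\ll X^{\nu-2}R^{-1/3},$$
which completes the proof.
\end{proof}

\section{The non-correlation estimate}\label{sec:noncorr}

We now prove Proposition \ref{prop:noncorr}. Let $\Delta$ be the discriminant of $P$
in case (A), and let $\Delta=1$ otherwise. A term with $P(n)=0$ is negligible. For a
function $G$ on the non-zero integers, put
$$\langle G\rangle=\sum_{n\in I,\ P(n)\neq0}G(P(n))U(n)\Phi(n),$$
and write $G\approx G'$ if $\langle G-G'\rangle\ll NE^{-1/4}$. We shall show that
$r_f\approx\bar r_f\approx r_f^Z$.

Call $\cP$ \emph{suitable} if it consists of primes $p\in[Y,(1+1/E)Y]$ with
$(\frac\Delta p)=1$, and if
$$\Sigma:=\deg P\cdot\sum_{p\in\cP}\frac1p\gg\frac1{E\cL}.$$
Note that $\Sigma\ll1/E$. Chebotarev's theorem for a fixed extension holds with error
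$O(x\exp(-c'\sqrt{\log x}))$; see \cite{LO}. By \eqref{eq:par}, any Frobenius
condition compatible with $(\frac\Delta p)=1$ therefore defines a suitable set.

\subsection{Inserting a prime}
Let $\cP$ be suitable. We consider two kinds of data $(F,\mu,\mathcal Z)$.
\begin{enumerate}[(a)]
\item $F=Az_1^2+Bz_1z_2+Cz_2^2$ is a form of discriminant $D$ with $A>0$,
$\mu(z)=Az_1+\frac12(B+\sqrt D)z_2$, and $\mathcal Z=\mathcal F_F\cap\Z^2$. Each
$p\in\cP$ splits in $\KK=\QQ(\sqrt D)$, and $\fp$ is one of the primes above it.
\item $F(a,b)=ab$, the form $\mu$ is $a$ or $b$, and $\fp=p$. The set $\mathcal Z$
consists of the $(a,b)$ in one class modulo $q_0$ with $a>Z'$ and $\pm b>Z''$, for a
fixed sign and some $Z',Z''\geq Z/Y$.
\end{enumerate}

\begin{lemma}\label{lem:insert}
In both situations the function
$$G(m)=\sum_{z\in\mathcal Z,\ F(z)=m}\Big(\sum_{p\in\cP}1_{\fp\mid\mu(z)}-\Sigma\Big)$$
satisfies $\langle G\rangle\ll NR^{-1/4}$.
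\end{lemma}

\begin{proof}
Let $\alpha,\tilde\alpha$ be the leading coefficients of $P,\tilde P$.

\emph{Cases \textup{(A)} and \textup{(B)}.} We introduce a variable
$w\in\Z^{\nu-2}$ with
$$\kappa P(n)=Q_0(w)+h.$$
In case (A), take $\nu=3$, let $w=P'(n)$ be the derivative, and put $\kappa=4\alpha$,
$Q_0=w^2$ and $h=-\Delta$. In case (B), take $\nu=4$ and write $U(n)$ as the number of
$w\in\mathcal F_{\tilde f}$ with $\tilde f(w)=\tilde P(n)$. Here
$\kappa=\tilde\alpha$, $Q_0=\alpha\tilde f$, and $h$ is the non-zero constant
$\tilde\alpha P-\alpha\tilde P$.

Now $\langle G\rangle$ is a sum over integer points of the quadric
$$Q(z,w):=\kappa F(z)-Q_0(w)=h,$$
subject to conditions of the kind that define a region, and $n$ is a polynomial of
degree at most $2$ in $w$. With $X_0=N^{1/(\nu-2)}$, these points satisfy
\begin{equation}\label{eq:size}
|w|^2\ll|F(z)|\ll X_0^2.
\end{equation}
If $Q$ is definite or $V(\Z)$ is empty, the claim is trivial. If $\nu=3$, then
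$-h\det Q$ is in the square class of $D\Delta$ in (a) and of $\Delta$ in (b), so it is
not a square.

Modulo $\fp$, the form $F$ is the product of $\mu$ and an independent linear form.
Let $s_p$ be the number of zeros of $Q_0+h$ modulo $p$. Thus $s_p=2$ in case (A) and
$s_p=p\pm1$ in case (B), and
$$\delta_p=\frac{ps_p}{(p-1)p^{\nu-2}+ps_p}=\frac{\deg P}p+O(p^{-2}).$$
We may therefore replace $\Sigma$ by $\sum_p\delta_p$ at a cost of
$O(N\cL^{O(1)}/Y)$.

In situation (a), we apply Proposition \ref{prop:TK} with $X\asymp X_0$. If
$\gamma\in\Gamma_Q$ preserves $\KK\mu$, it also preserves the conjugate line. Hence it
preserves the subspace $z=0$ and its orthogonal complement, so that
$\gamma\in\mathrm O(F,\Z)\times\mathrm O(Q_0,\Z)$. There are $O(\cL^2)$ such $\gamma$
with $|\gamma|\leq N$, and the proposition gives the bound $O(NR^{-1/3})$.

In situation (b), we treat the points with $|a|\leq|b|$; the others are handled
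symmetrically. Split them into $O(\cL)$ ranges $X<|a|\leq2X$, where
$N^{\eta/2}\leq X\ll X_0$. For $\zeta\in\Z^{\nu-2}$, the map
$$\gamma_\zeta(a,b,w)=\big(a,\ b+\zeta\cdot\nabla Q_0(w)+\kappa aQ_0(\zeta),\
w+\kappa a\zeta\big)$$
belongs to $\Gamma_Q$. Divide our points into the cells
$$w/(\kappa a)\in\zeta+[0,1)^{\nu-2}.$$
By \eqref{eq:size} there are $O((X_0/X)^{\nu-2})$ non-empty cells. The map
$\gamma_\zeta^{-1}$ takes such a cell to a set on which $|w|\ll X$, and hence, by the
equation of the quadric, $|b|\ll X$. This set is a region in $V_{O(X)}$. We apply
Proposition \ref{prop:TK} to it, with the linear form $\mu\circ\gamma_\zeta$. Summing
over $\zeta$ and $X$ then gives $O(N\cL R^{-1/3})$.

It remains to verify the hypothesis on \eqref{eq:orbit}. After conjugating by
$\gamma_\zeta$, we must count the points $\gamma v$ in the cell of $v$, where
$\gamma\in\Gamma_Q$, $|\gamma|\leq N^{O(1)}$ and $\mu\circ\gamma=\pm\mu$. (No other
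multiple of the primitive form $\mu$ can occur.) Such a $\gamma$ preserves the
hyperplane $\mu=0$ and the radical of $Q$ on it. Hence
$$w\circ\gamma=\gamma_0w+\mu\zeta',\qquad\gamma_0\in\mathrm O(Q_0,\Z),\quad
\zeta'\in\Z^{\nu-2}.$$
There are $O(\cL)$ choices for $\gamma_0$ and the sign, and each determines the value
of $w/\mu$ at $\gamma v$ modulo $\Z^{\nu-2}$. But $w/\mu$ varies by only $O(1)$ on a
cell. For $\mu=a$ this holds by construction, and for $\mu=b$ it holds because
\eqref{eq:size} gives $|w|\ll|b|$. As a point of the quadric with $\mu\neq0$ is
determined by $\mu$ and $w$, there are $O(\cL)$ points in all.

\emph{Case \textup{(C)}.} Opening the divisor sum, we may write $U$ on a subinterval
of $I$, outside which it vanishes, as $\sum_jc_j1_{n\equiv n_j\,(e_j)}$. Here
$$e_j\leq N^\eta E^{O(1)},\qquad\sum_j|c_j|\tau(e_j)/e_j\leq E^{O(1)},$$
and any $p\in\cP$ that divides $e_j$ also divides $\tilde P(n_j)$. Consider one term,
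with modulus $e$. On its progression such a prime $p$ never divides $P(n)$, so
$\fp\nmid\mu(z)$. We may thus delete these primes from $\cP$, which changes $\Sigma$
by $O(\cL/Y)$.

By \eqref{eq:rho}, the congruence conditions restrict $z$ to at most
$e\tau(e)E^{O(1)}$ classes modulo $e'=|\alpha|eq_0$. The range of $z$ is covered by
$O(\cL^2)$ disjoint boxes, with sides $X_1,X_2\gg Z/Y$ satisfying $X_1X_2\ll N$. We use
one box in (a) and dyadic boxes in (b). Note that $X_i/e'\geq N^\eta$. In each box and
class, fix $z_2$ in (a), and fix the coordinate other than $\mu$ in (b). The remaining
coordinate runs over $O(1)$ progressions of difference $e'$. On these, $n$ is a
polynomial of degree at most $2$, and $\fp\mid\mu(z)$ singles out one class modulo $p$.
By Lemma \ref{lem:lines}, each box and class contributes $O(Ne^{-2}R^{-1/3})$, which
also absorbs the change in $\Sigma$. The total is $O(NE^{O(1)}R^{-1/3})$.
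\end{proof}

\subsection{Passing to the genus}
Let $\mathcal O$ be the order of discriminant $D$. Identify the group $\cC$ of proper
classes of forms with the narrow class group of $\mathcal O$, and with
$\operatorname{Gal}(\mathbb H/\KK)$, where $\mathbb H$ is the narrow ring class field.
The genera are the cosets of $\cC^2$. Let $\cC_0$ be the subgroup fixing $\sqrt\Delta$
if $\sqrt\Delta\in\mathbb H$, and let $\cC_0=\cC$ otherwise.

We claim that $\cC_0^2=\cC^2$. If not, some character of $\cC$ is trivial on $\cC_0^2$
but not on $\cC^2$. Its square then has kernel $\cC_0$, of index $2$. So the character
cuts out a cyclic quartic extension of $\KK$ containing $\sqrt\Delta$, and $\Delta$ is
exceptional.

In situation (a), $\mu$ maps $\Z^2$ onto an invertible ideal $\fa$ of norm $A$, and
$r_F(m)=r_{[\fa]}(m)$ counts the elements of $\fa$ of norm $Am$ up to units of norm
$1$. The elements divisible by $\fp$ form the ideal $\fa\fp$, where we identify $\fp$
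with $\fp\cap\mathcal O$. Dividing the estimate of Lemma \ref{lem:insert} by $\Sigma$,
we get
\begin{equation}\label{eq:hecke}
r_{\mathcal A}(m)\approx\frac1\Sigma\sum_{p\in\cP,\ p\mid m}r_{\mathcal A[\fp]}(m/p)
\qquad(\mathcal A\in\cC).
\end{equation}
Given $\mathcal B\in\cC_0$, Chebotarev's theorem for $\mathbb H(\sqrt\Delta)/\KK$
provides a suitable $\cP$ with all $\fp$ in $\mathcal B$. The conjugate primes lie in
$\mathcal B^{-1}$. Apply \eqref{eq:hecke} to $\mathcal A$ with the primes $\fp$, and to
$\mathcal A\mathcal B^2$ with their conjugates. The right-hand sides agree, so
$r_{\mathcal A}\approx r_{\mathcal A\mathcal B^2}$. Averaging over $\mathcal B$ gives
$r_f\approx\bar r_f$.

\subsection{Removing the large divisors}
If $D<0$, all functions below are taken to vanish for $m<0$. For $\lambda\in\{1,Y\}$
put
$$M_\lambda(m)=\sigma^*(m)
\sum_{\substack{ab=m\\ a>Z/\lambda,\ |b|>\lambda m_0Z}}\chi(a).$$
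Suppose that $\sigma^*(m)\neq0$ and $m_1>Z^2$. By \eqref{eq:hilbert}, the divisors $a$
of $m_1$ with $a\leq Z$ and those with $m_1/a\leq Z$ contribute equally to
\eqref{eq:siegel}. The $n\in I$ for which $m=P(n)$ has $\sigma^*(m)\neq\sigma(m)$ or
$|m|\leq q_0Z^2$ number $O(NE^{-1/2})$. So \eqref{eq:holder} gives
$$\bar r_f\approx r_f^Z+\frac{c_f}{2L(1,\chi)}M_1,$$
and it remains to prove that $M_1\approx0$.

Let $\epsilon=\pm1$. Since neither $D$ nor $D\Delta$ is a square, there is a suitable
$\cP$ on which $\chi=\epsilon$. Once the sign of $b$ and the class of $(a,b)$ modulo
$q_0$ are fixed, $\sigma^*(m)\chi(a)$ is constant, and if it is non-zero then $m_0$ is
constant too. We may therefore apply Lemma \ref{lem:insert}, in situation (b), to the
sums $M_\lambda$. The resulting loss of $E^{O(1)}$ is harmless. With $\mu=a$ we obtain
\begin{align}
M_1(m)&\approx\frac{\sigma^*(m)}\Sigma\sum_{p\in\cP}
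\sum_{\substack{ab=m,\ p\mid a\\ a>Z,\ |b|>m_0Z}}\chi(a)\notag\\
&=\epsilon\,\frac{\sigma^*(m)}\Sigma\sum_{p\in\cP}
\sum_{\substack{ab=m,\ p\mid b\\ a>Z/p,\ |b|>pm_0Z}}\chi(a),\label{eq:move}
\end{align}
where the prime $p$ has been moved from $a$ to $b$.

Now replace $p$ by $Y$ in the two inequalities in \eqref{eq:move}. This has no effect
unless $m$ has a divisor $pe$ with $p\in\cP$ and $Z^*/(1+1/E)\leq e\leq Z^*$, where
$Z^*\in\{Z/Y,Z\}$. (Take $e=a$ or $e=|b|/(pm_0)$, respectively.) The number of $n\in I$
for which $P(n)$ has such a divisor is
$$\ll N\sum_{p\in\cP}\sum_e\frac{\tau(e)}{pe}\ll N\cL E^{-2}.$$
By \eqref{eq:holder}, the replacement costs $O(NE^{-3/2}\cL^{O(1)}/\Sigma)$, which is
$O(NE^{-1/4})$. A second application of Lemma \ref{lem:insert}, with $\mu=b$, removes
the sum over $p$ and leaves
$$M_1\approx\epsilon M_Y.$$
This holds for both signs $\epsilon$, while $M_1$ and $M_Y$ do not depend on
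$\epsilon$. Hence $M_1\approx0$. This proves Proposition \ref{prop:noncorr}, and with
it Theorem \ref{thm:main}. \qed

\end{document}
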